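\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\def\OO{{\mathcal O}}
\def\D{\mathbf{D}}
\def\E{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\GG{\mathcal{G}}
\def\LL{\mathbb{L}}
\def\C{\mathbf{C}}
\def\Pic{{\rm Pic}}
\def\Aut{{\rm Aut}}
\def\id{{\rm id}}
\def\ch{{\rm ch}}
\def\td{{\rm td}}
\def\Ext{{\rm Ext}}
\def\Supp{{\rm Supp}\,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Derived invariance of non-vanishing loci]{Derived invariance of non-vanishing loci up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setlength{\parskip}{.09 in}
\maketitle

\section{The conjecture and the results}

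This note concerns Popa's conjecture that derived equivalent varieties have isomorphic non-vanishing loci, proved in \cite{popa} for surfaces. We prove it in dimension at most five and for irregular sixfolds. In arbitrary dimension we prove it for the three lowest and the three highest cohomological degrees, and for all degrees when the kernel of the equivalence is a sheaf. We do not obtain the conjecture in full; the end of \S3 explains what is left.

For a smooth projective complex variety $X$, let $\D(X)$ be its bounded derived category, and consider the reduced closed subsets
$$V^i_m(\omega_X):=\{\alpha~|~h^i(X,\omega_X\otimes\alpha)\ge m\}\subseteq \Pic^0(X),\qquad V^i(\omega_X):=V^i_1(\omega_X).$$

\begin{conjecture}[Popa \cite{popa}]\label{conj}
If $\D(X)\simeq\D(Y)$, then $V^i(\omega_X)\simeq V^i(\omega_Y)$ for every $i$.
\end{conjecture}

Fix an equivalence $\Phi:\D(X)\to\D(Y)$ with kernel $\E$, and let $n=\dim X=\dim Y$. By Rouquier \cite{rouquier}, $\Phi$ induces an isomorphism of algebraic groups
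$$\rho:\Aut^0(X)\times\Pic^0(X)\longrightarrow \Aut^0(Y)\times\Pic^0(Y).$$
By \cite[Lemma 3.1]{PS}, $\rho(\id,\alpha)=(\psi,\beta)$ holds exactly when
\begin{equation}\label{rouq}
(\id\times\psi)^*\E\simeq\E\otimes(\alpha^{-1}\boxtimes\beta).
\end{equation}
We say that \emph{$\Phi$ preserves $V^i$} if
$$\rho\big(\{\id\}\times V^i_m(\omega_X)\big)=\{\id\}\times V^i_m(\omega_Y)\quad{\rm for~all~}m\ge1.$$
This is the strong form of the conjecture (cf.\ \cite{LP}, \cite{CP}). It implies Conjecture \ref{conj} in degree $i$, along with all the variants in \cite{popa}.

\begin{theorem}\label{main}
Let $\Phi:\D(X)\to\D(Y)$ be an equivalence of smooth projective complex varieties of dimension $n$.

\noindent
(i) $\Phi$ preserves $V^i$ for $i\le2$ and for $i\ge n-2$.

\noindent
(ii) Let $G$ be a connected component of a general fiber of the Albanese map of $X$ onto its image. If
$$\dim G\le 5+\max\{0,\ \kappa(G,\omega_G),\ \kappa(G,\omega_G^{-1})\},$$
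then $\Phi$ preserves $V^i$ for all $i$.
\end{theorem}

\begin{corollary}\label{low}
Conjecture \ref{conj} holds, in its strong form, if $n\le5$, if $X$ is an irregular sixfold, or more generally if the Albanese dimension, the Kodaira dimension or the anticanonical Iitaka dimension of $X$ is at least $n-5$.
\end{corollary}

The last two cases follow from (ii) and the easy addition inequality. Our second result has no numerical hypothesis. It applies for instance to every Fourier--Mukai partner that arises, through the universal sheaf, as a fine moduli space of sheaves.

\begin{theorem}\label{sheaf}
Suppose that the derived restrictions of $\E$ to $\{x\}\times Y$ and to $X\times\{y\}$ are shifts of sheaves for general $x$ and $y$; this holds if $\E$ is a sheaf. Then $\Phi$ preserves $V^i$ for all $i$.
\end{theorem}

The closest earlier results are the following.

\noindent
$\bullet$~~Lombardi \cite{lombardi} proved the invariance of $V^0$ and of $V^0\cap V^1$, and many cases of the conjecture for threefolds. Caucci--Pareschi \cite{CP} proved the conjecture for varieties of maximal Albanese dimension; see also \cite{CLP}.

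\noindent
$\bullet$~~Lombardi--Popa \cite{LP} reduced the invariance of the components of $V^i$ \emph{through the origin} to that of the Hodge number $h^{0,n-i}$.

\noindent
$\bullet$~~The numbers $h^{0,n}$ and $h^{0,n-1}$ are invariant by Hochschild homology, $h^{0,1}$ is invariant by Popa--Schnell \cite{PS}, and $h^{0,n-2}$ and $h^{0,2}$ are invariant by recent work of Abuaf \cite{abuaf2}, \cite{abuaf3}.

Together these give Theorem \ref{main}(i) for the components through the origin. For the remaining components, including the isolated points, there is an obstacle that Hodge numbers of varieties do not address. The automorphism $\psi$ in (\ref{rouq}) might be nontrivial, and then the cohomology of $\alpha$ corresponds to the cohomology of the fixed locus of $\psi$. To my knowledge the full conjecture was still open for threefolds.

We exclude such $\psi$ by combining the Lefschetz--Riemann--Roch formula with the Hodge--Riemann relations, on the fibers of a fibration common to $X$ and $Y$. Several ingredients come from elsewhere. The signature of the Mukai pairing was brought to bear on Hodge numbers in \cite{antieau}, and refined diagonal by diagonal in \cite{abuaf2}. Twisting Hochschild homology by $\rho$ is due to \cite{lombardi}, and the reduction to torsion points to \cite{LP}. Producing fibrations from the support of the kernel goes back to Kawamata \cite{kawamata}; see also \cite{toda}, \cite{CL}. The trace argument in \S3 is a twisted version of one in \cite{abuaf1}.

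\section{A proof of Theorem \ref{main}}

\noindent
{\bf The kernel.}
Let $p_X,p_Y$ be the projections from $X\times Y$. Operations on complexes are derived. We use the following standard facts \cite[Ch.\ 5--7]{huybrechts}. The kernel $\E$ also defines an equivalence $\Phi^t:\D(Y)\to\D(X)$. There is an isomorphism
$$v:\E\otimes p_X^*\omega_X\longrightarrow\E\otimes p_Y^*\omega_Y.$$
The support $\Sigma$ of $\E$ maps onto $X$ and onto $Y$ with connected fibers. Finally, on $X\times Y\times X$ one has
\begin{equation}\label{conv}
p_{13*}(\E_{12}^\vee\otimes\E_{32})\simeq\Delta_*\omega_X^{-1}[-n].
\end{equation}
Restricting (\ref{conv}) to the diagonal shows that $p_{X*}(\E^\vee\otimes\E)$ has no cohomology in negative degrees, and that its cohomology sheaf in degree zero is $\OO_X\cdot\id_\E$. The same holds for $Y$. Hence for any line bundle $N$ on an open set $U\subseteq Y$,
\begin{equation}\label{simple}
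{\rm Hom}_{X\times U}(\E,\E\otimes p_Y^*N)=H^0(U,N).
\end{equation}
In particular ${\rm End}(\E)=\C$.

\noindent
{\bf A common fibration.}
We first locate the directions in which $\Phi$ can move points.

\begin{proposition}\label{fib}
There are dense open sets $X^\circ\subseteq X$ and $Y^\circ\subseteq Y$, a smooth affine variety $B$ with trivial canonical bundle, and smooth projective surjections $f:X^\circ\to B$ and $g:Y^\circ\to B$ with connected fibers, such that:

\noindent
(a) $\Sigma\cap(X^\circ\times Y)=\Sigma\cap(X\times Y^\circ)\subseteq X^\circ\times_BY^\circ$.

\noindent
(b) $\omega_{X^\circ}$ and $\omega_{Y^\circ}$ are torsion line bundles.
\end{proposition}

\begin{proof}
Let $\Sigma^y\subseteq X$ be the fiber of $\Sigma$ over $y\in Y$. Call two points of $X$ equivalent if they are joined by a chain of sets $\Sigma^y$. Campana's quotient theorem \cite{campana}, in the form \cite[IV.4.16]{kollarbook}, applies to any proper family of connected closed subsets of a normal projective variety. It gives a dense open set $X^\circ$ and a proper surjection $f:X^\circ\to B$ whose fibers are entire equivalence classes. After shrinking, $B$ is as in the statement and $f$ is smooth.

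A set $\Sigma^y$ which meets $X^\circ$ lies in one fiber of $f$. So for the open set $Y^\circ=\{y~|~\Sigma^y\subseteq X^\circ\}$ the two intersections in (a) coincide; call them $\Sigma^\circ$. The image of $\Sigma^\circ$ in $B\times Y^\circ$ is closed, and maps properly and bijectively onto the normal variety $Y^\circ$. It is therefore the graph of a morphism $g$. Since $\Sigma^\circ\to B$ is proper with connected fibers and $\Sigma^\circ\to Y^\circ$ is surjective, $g$ is proper with connected fibers. Shrinking $B$ makes it smooth. This proves (a).

For (b), let $C_X=\bigoplus_{j=0}^nL^j$ with $L$ very ample on $X$, and define $C_Y$ similarly. A complex $A$ with $H^*(X,C_X\otimes A)=0$ is zero \cite[Theorem 4]{orlov}. By base change it follows that
$$\Supp\Phi(C_X\otimes A)=p_Y\big(\Sigma\cap(\Supp A\times Y)\big),$$
and likewise for $\Phi^t$. Take a point $x$ in a fiber $F$ of $f$, and put
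$$A_0=\OO_x,\qquad A_{k+1}=\Phi^t\big(C_Y\otimes\Phi(C_X\otimes A_k)\big).$$
Then $\Supp A_k$ consists of the points joined to $x$ by a chain of length at most $k$. These closed sets exhaust the irreducible variety $F$, so one of them equals $F$. On the other hand $A_k\otimes\omega_X\simeq A_k$, because of $v$. Restricting a suitable cohomology sheaf of $A_k$ to $F$, we get a sheaf $A$ of positive rank on $F$ with $A\otimes\omega_F\simeq A$. Taking determinants shows that $\omega_F$ is torsion.

For each $m$, the locus in $B$ where $\omega_F^m$ is trivial is closed, so it is all of $B$ for some $m=m_0$. By the seesaw theorem, $\omega_{X^\circ}^{m_0}$ has a trivialization $s_X$ after shrinking $B$. By (a) and (\ref{simple}), the isomorphism $v^{m_0}$ carries $s_X$ to a trivialization $s_Y$ of $\omega_{Y^\circ}^{m_0}$.
\end{proof}

From now on $F$ and $F'$ are the fibers of $f$ and $g$ over a point $b\in B$. We put $d=\dim F=\dim F'$ and $q(F)=h^{1,0}(F)$. Note that $c_1(F)$ and $c_1(F')$ vanish in rational cohomology.

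\noindent
{\bf Twists and their Hodge bundles.}
A line bundle with a trivialized power is a unitary local system of finite order. We regard in this way the torsion points of $\Pic^0(X)$ and $\Pic^0(Y)$, and also $\omega_{X^\circ}$ and $\omega_{Y^\circ}$, by means of $s_X$ and $s_Y$. A \emph{twist} is a triple
$$(P,Q,\psi)=(\alpha\otimes\omega_X^j,\ \beta\otimes\omega_Y^j,\ \psi),$$
where $j\in\mathbf Z$, $\alpha\in\Pic^0(X)$ is torsion, and $\rho(\id,\alpha)=(\psi,\beta)$. Twists form a group, and $\psi$ has finite order. With $\theta=\id\times\psi$, the isomorphisms (\ref{rouq}) and $v$ give an isomorphism
\begin{equation}\label{u}
u:\theta^*\E\longrightarrow\E\otimes(P^{-1}\boxtimes Q).
\end{equation}
Thus $\theta$ preserves $\Sigma$, and by Proposition \ref{fib}(a) the automorphism $\psi$ preserves $Y^\circ$ and each fiber of $g$.

Consider the Hodge bundles
$$\HH^r_X(P)=f_*(\Omega^r_{X^\circ/B}\otimes P),\qquad \HH^r_Y(Q)=g_*(\Omega^r_{Y^\circ/B}\otimes Q).$$
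Fix an ample class $\ell$ on $X$. We give $\HH^r_X(P)$ the $L^2$ metric for a K\"ahler metric on $F$ in the class $\ell$, divided by the volume of $F$. Up to a constant this is the Hodge metric $\int_F\sigma\wedge\bar\sigma\wedge\ell^{d-r}$. We do the same on $Y$, and we write $\cong$ for a holomorphic isometry of Hermitian bundles on $B$.

\begin{proposition}\label{key}
Let $(P,Q,\psi)$ be a twist. Assume that $r\le2$, or $r\ge d-2$, or $d-q(F)\le5$.

\noindent
(a) If $\psi=\id$, then $\HH^r_X(P)\cong\HH^r_Y(Q)$.

\noindent
(b) If $\psi\ne\id$, then $\HH^r_X(P)=0$.
\end{proposition}

The proof occupies the next three steps.

\noindent
{\bf A twisted Mukai isometry.}
For a class $a$ of degree $k$ with values in a unitary local system of rank one, put $a^*=(\sqrt{-1})^k\,\bar a$. This has values in the dual system, and $(aa')^*=a^*a'^*$.

Let $Z$ run through the connected components of the fixed locus of $\psi$ on $F'$. Let $\lambda_j\ne1$ be the eigenvalues of $\psi^*$ on the conormal bundle of $Z$, and let $-x_j$ be the corresponding Chern roots. Set
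$$t_Z=\td(Z)\prod_j(1-\lambda_je^{-x_j})^{-1},\qquad\delta_Z=\prod_j\lambda_j.$$

\begin{lemma}\label{mukai}
Each $Q|_Z$ has a structure of local system of finite order, equal to the given one if $\psi=\id$, for which there is a linear map
$$\phi=(\phi_Z):H^*(F,P)\longrightarrow\bigoplus_ZH^*(Z,Q)$$
with the following properties.

\noindent
(a) $\phi$ preserves the difference $p-q$ of Hodge indices, and
$$\int_Fa^*a'=\sum_Z\int_Z\phi_Z(a)^*\,\phi_Z(a')\,t_Z.$$
In particular $\phi$ is injective.

\noindent
(b) $\phi_Z=0$ unless $\delta_Z=1$.

\noindent
(c) If $\psi=\id$, then as $b$ varies the maps $\phi$ form a morphism of local systems.
\end{lemma}

\begin{proof}
Choose $m$ divisible by $m_0$ and by the order of $\alpha$, and let $s$ be the flat trivialization of $P^m$ on $X^\circ$. By (\ref{simple}), the $m$-th iterate of (\ref{u}) is multiplication by $s^{-1}\boxtimes s'$, for a trivialization $s'$ of $\bigotimes_{k<m}\psi^{k*}Q$ on $Y^\circ$. On $Z$ this trivializes $Q^m$, which defines the local system. If $\psi=\id$, then $u^m$ is a constant multiple of the isomorphism given by $v^{jm}$, since ${\rm End}(\E)=\C$. After rescaling $u$, we then recover the given structure on $Q$.

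\emph{Chern characters of pairs.} Let $S$ be a smooth variety with an automorphism $\theta$ such that $\theta^m=\id$, and let $\Lambda$ be a line bundle with a trivialization of $\bigotimes_{k<m}\theta^{k*}\Lambda$. By a \emph{pair} we mean a coherent sheaf $A$ with an isomorphism $u:\theta^*A\to A\otimes\Lambda$ whose $m$-th iterate is this trivialization. A complex with such an isomorphism has a class in the Grothendieck group of pairs, the alternating sum of its cohomology sheaves. Derived pullback, tensor product, duality and proper pushforward are defined on these classes, because the usual spectral sequences are functorial in $u$. By d\'evissage, pairs supported on a $\theta$-stable subvariety have the same Grothendieck group as pairs on that subvariety.

If $\theta=\id$, pass to the \'etale cover on which $\Lambda$ has a tautological flat section $\epsilon$. There $A$ splits into eigensheaves $A_\zeta$ for $u$, with $\zeta^m=1$. The class $\sum_\zeta\zeta\,\ch(A_\zeta)\otimes\epsilon$ descends to a class $\ch(A,u)\in H^*(S,\Lambda)$. It is a sum of classes of type $(p,p)$, it is multiplicative, and the dual pair has Chern character $\ch(A,u)^*$.

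\emph{The relative kernel.} Let $\iota:W=X^\circ\times_BY^\circ\hookrightarrow X^\circ\times Y^\circ$. By d\'evissage, the class of $(\E,u)$ is $\iota_*\gamma$ for a class $\gamma$ of pairs on $W$.

The isomorphism $u$ induces an isomorphism from (\ref{conv}) to its tensor product with $P\boxtimes P^{-1}$, a line bundle which is canonically trivial on the diagonal. This isomorphism is multiplication by a constant. The constant is $1$: after restriction to the diagonal, it acts on $p_{X*}(\E^\vee\otimes\E)$ through conjugation by $u$, which fixes $\id_\E$.

The normal bundle of $\iota$ has rank $n-d$, trivial determinant and trivial $\theta$-action. Hence $(\iota_*\gamma)^\vee=(-1)^{n-d}\iota_*(\gamma^\vee)$. The two pullbacks of $W$ to $X^\circ\times Y^\circ\times X^\circ$ meet transversally. So (\ref{conv}) gives, by d\'evissage, the following identity on $X^\circ\times_BX^\circ$:
\begin{equation}\label{relconv}
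p_{13*}(\gamma_{12}^\vee\cdot\gamma_{32})=(-1)^d\,[\Delta_*\omega_{X^\circ}^{-1},\id].
\end{equation}

\emph{The map $\phi$.} Let $c_Z\in H^*(F\times Z,P^{-1}\boxtimes Q)$ be the Chern character of the restriction of $\gamma$, and define
$$\phi_Z(a)={\rm pr}_{Z*}\big({\rm pr}_F^*(a\sqrt{\td(F)})\cdot c_Z\big).$$
This preserves $p-q$. If $\psi=\id$, then $c_Z$ and $\td(F)$ are restrictions of global classes on $W$ and $X^\circ$, which gives (c).

Restrict (\ref{relconv}) to the fiber over $b$. On an \'etale cover of $F\times F$ trivializing $P\boxtimes P^{-1}$, the product $\gamma_{12}^\vee\cdot\gamma_{32}$ is an ordinary $\mathbf Z/m$-equivariant class. The Lefschetz--Riemann--Roch theorem \cite{BFQ} computes the Chern character of its pushforward by restricting to the fixed loci, multiplying by $t_Z$ and integrating. It yields
$$\sum_Zp_{13*}\big((c_Z)_{12}^*\,(c_Z)_{32}\,t_Z\big)=(-1)^d\Delta_*\big(\td(F)^{-1}\big).$$
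We have $({\rm pr}_{Z*}x)^*=(-1)^d{\rm pr}_{Z*}(x^*)$, and $\td(F)^*=\td(F)$ because $c_1(F)=0$. The identity in (a) now follows from the projection formula.

\emph{Proof of (b).} Both sides of $v$ carry an isomorphism of the type (\ref{u}), where we use the natural action of $\psi$ on $\omega_Y$. Since ${\rm End}(\E)=\C$, these agree up to a constant $\delta$. The canonical bundles have zero first Chern class on the fibers, and $\psi$ acts on $\omega_Y|_Z$ by $\delta_Z$. Taking Chern characters gives $\delta\,c_Z=\delta_Z\,c_Z$. Thus $\phi_Z=0$ unless $\delta_Z=\delta$.

To see that $\delta=1$, use the identities
$$\td(Z)^*=\td(Z)e^{-c_1(Z)},\qquad 1-\bar\lambda e^{x}=-\bar\lambda e^x(1-\lambda e^{-x}).$$
Together with $c_1(F')=0$, they give $t_Z^*=(-1)^{d-\dim Z}\delta_Zt_Z$. So for classes $z,z'$ on $Z$ whose degrees have the same parity $k$,
$$\overline{\int_Zz^*z'\,t_Z}=(-1)^{d+k}\,\delta_Z\int_Zz'^*z\,t_Z.$$
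The form $\int_Fa^*a'$ obeys the same rule with $1$ in place of $\delta_Z$, and it is nondegenerate. By (a), either $H^*(F,P)=0$ or $\delta=1$.
\end{proof}

\noindent
{\bf Forms of degree at least $d-2$.}
We prove Proposition \ref{key} for $r\ge d-2$.

Suppose first that $\psi\neq\id$, and choose $b$ such that $\psi$ is nontrivial on $F'$. A component $Z$ with $\delta_Z=1$ is not a divisor, so $\dim Z\le d-2$. If $H^{r,0}(F,P)\ne0$, then by hard Lefschetz there is a nonzero class $a\in H^{d,d-r}(F,P)$. Its image $\phi(a)$ is nonzero and has $p-q=r$. This forces $r=d-2$, and each nonzero $\phi_Z(a)$ is a holomorphic form of top degree on a component $Z$ of codimension two. The eigenvalues on such a component are $\lambda_Z$ and $\bar\lambda_Z$. Therefore
$$\int_Fa^*a=\sum_Z|1-\lambda_Z|^{-2}\int_Z\phi_Z(a)^*\phi_Z(a).$$
The nonzero terms on the right all have the same argument, so their sum is nonzero. The left side vanishes, since $a$ has type $(d,2)$. This contradiction proves (b).

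Now suppose that $\psi=\id$. Put $\mathbb H=\bigoplus_kR^kf_*P$ and $\mathbb H'=\bigoplus_kR^kg_*Q$, the direct images of the local systems. Lemma \ref{mukai} gives an injection $\mathbb H\to\mathbb H'$, and its analogue for $\Phi^t$ shows that the ranks agree. After multiplying by $\sqrt{\td(F')}$, we obtain an isomorphism of local systems $\phi:\mathbb H\to\mathbb H'$ which preserves $p-q$ and the forms $\int a^*a'$.

Both sides are sums of polarizable complex variations of Hodge structure. By Deligne \cite[1.12--1.13]{deligne}, they are semisimple, and each irreducible constituent $\LL$ carries such a variation, unique up to renumbering. Moreover the decompositions
$$\mathbb H=\bigoplus_\LL\LL\otimes M_\LL,\qquad\mathbb H'=\bigoplus_\LL\LL\otimes M'_\LL$$
respect Hodge types, for constant bigradings on the multiplicity spaces. Normalize $\LL$ to have types $(-s,s)$ with $s\ge0$, and $\LL^{0,0}\ne0$. Then $M_\LL^{p,q}=0$ for $q<0$, and hence
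\begin{equation}\label{iso}
\HH^r_X(P)=\bigoplus_\LL\LL^{0,0}\otimes M_\LL^{r,0}.
\end{equation}
The metric on the left is the restriction of a flat Hermitian form. By Schur's lemma the sum is orthogonal, and each term has the product of the Hodge metric of $\LL^{0,0}$ with a constant metric. The same holds for $Y$. So it suffices to show that $\dim M_\LL^{r,0}=\dim M_\LL'^{\,r,0}$.

Consider the bigraded subspace $U=\LL^{0,0}_b\otimes M_\LL$ of $H^*(F,P)$. It is stable under $\ell$ and satisfies hard Lefschetz, and $\phi$ maps it onto the corresponding subspace for $F'$. Let $U_r$ be its part with $p-q=r$. Then
$$\dim U_d=\dim U^{d,0},\qquad\dim U_{d-1}=2\dim U^{d-1,0},$$
which settles $r=d$ and $r=d-1$. For $r=d-2$ there is an orthogonal decomposition
$$U_{d-2}=\big(U^{d-2,0}\oplus\ell^2U^{d-2,0}\big)\oplus\ell U^{d-2,0}\oplus U^{d-1,1}_{\rm prim}$$
for the Hermitian form $\int a^*a'$. By the Hodge--Riemann relations the first summand is hyperbolic, and the last two are definite, with opposite signs depending only on $d$. Thus one of the two indices of the form, determined by $d$, equals $2\dim U^{d-2,0}$. Since $\phi$ is an isometry, this proves (a).

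\noindent
{\bf The remaining degrees.}
Give $F$ the Ricci-flat K\"ahler metric in the class $\ell$, which exists by Yau's theorem. By Bochner's principle, holomorphic vector fields and holomorphic forms with values in a local system of finite order are parallel. So the norm of an element of $\HH^r_X(P)$ is its pointwise norm at any point of $F$.

The Hodge star operator preserves parallel forms. Consequently the wedge product is a perfect pairing which induces a holomorphic isometry
\begin{equation}\label{dual}
\HH^r_X(P)\cong\HH^{d-r}_X(P^{-1}\otimes\omega_X^{-1})^\vee\otimes\HH^d_X(\omega_X^{-1}),
\end{equation}
where the last factor is a line bundle. The same holds on $Y$. We apply the previous step to the twists
$$(P^{-1}\otimes\omega_X^{-1},\ Q^{-1}\otimes\omega_Y^{-1},\ \psi^{-1})\quad{\rm and}\quad(\omega_X^{-1},\omega_Y^{-1},\id).$$
This proves Proposition \ref{key} for $r\le2$. In particular the bundle $\mathcal A=\HH^1_X(\OO_X)$ is isometric to $\HH^1_Y(\OO_Y)$, and $q(F)=q(F')$.

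Put $d_0=d-q(F)$. The holomorphic vector fields on $F$ span a trivial parallel subbundle of $T_F$ of rank $q(F)$. Its orthogonal complement, of rank $d_0$, is the common kernel of the holomorphic one-forms. Let $\GG^j_X(P)\subseteq\HH^j_X(P)$ consist of the forms killed by contraction with all holomorphic vector fields on the fiber. It vanishes for $j>d_0$, and on each fiber the wedge product is an isometry
$$\bigoplus_j\wedge^{r-j}\mathcal A\otimes\GG^j_X(P)\longrightarrow\HH^r_X(P).$$
It follows that $\GG^j_X(P)$ has constant rank. Being the kernel of a holomorphic bundle map, it is a holomorphic subbundle, and the displayed isometry is holomorphic.

Hermitian holomorphic bundles on $B$ satisfy cancellation for direct sums. Indeed, holomorphic isometries are the unitary maps parallel for the Chern connections, and unitary holonomy representations are semisimple. In the Grothendieck ring of such bundles,
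$$\sum_{r=0}^d[\HH^r_X(P)]\,t^r=\Big(\sum_{k=0}^{q(F)}[\wedge^k\mathcal A]\,t^k\Big)\Big(\sum_{j=0}^{d_0}[\GG^j_X(P)]\,t^j\Big).$$
The first factor on the right has invertible constant and leading coefficients, and it is the same for $Y$. So the three lowest and three highest coefficients on the left determine those of the second factor. If $d_0\le5$, these are all of its coefficients. Comparing with $Y$ when $\psi=\id$, and with the zero polynomial when $\psi\ne\id$, completes the proof of Proposition \ref{key}.

\noindent
{\bf From the fibers to $X$ and $Y$.}
Choose a smooth projective compactification $\bar B$ of $B$ with simple normal crossing boundary. Choose smooth birational models $\bar X\to X$ and $\bar Y\to Y$, unchanged over $X^\circ$ and $Y^\circ$, on which $f$ and $g$ extend to morphisms $\bar f$ and $\bar g$ to $\bar B$. For torsion $\alpha\in\Pic^0(X)$, put
$$\mathcal S^k_X(\alpha)=R^k\bar f_*(\omega_{\bar X}\otimes\alpha).$$
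We apply two theorems of Koll\'ar to the cyclic \'etale cover defined by $\alpha$, and take eigenspaces.

The first \cite[Theorem 3.1]{kollar} says that the derived direct image of the canonical bundle is the sum of its shifted cohomology sheaves. Hence
\begin{equation}\label{leray}
H^i(X,\omega_X\otimes\alpha)\simeq\bigoplus_{k=0}^dH^{i-k}\big(\bar B,\mathcal S^k_X(\alpha)\big).
\end{equation}
The second \cite[Theorem 2.6]{kollar} says that $\mathcal S_X^k(\alpha)\otimes\omega_{\bar B}^{-1}$ is the upper canonical extension of the Hodge bundle $R^kf_*(\omega_{X^\circ/B}\otimes\alpha)$, which $\ell^k$ identifies with $\HH^{d-k}_X(\alpha)$. By the Hodge norm estimates, this means that $\mathcal S^k_X(\alpha)$ is the sheaf of holomorphic sections of $\omega_B\otimes\HH^{d-k}_X(\alpha)$ which are locally square integrable on $\bar B$; see \cite[Corollary 4.10]{SZ}. Thus, by GAGA, the sheaf $\mathcal S^k_X(\alpha)$ depends only on the Hermitian holomorphic bundle $\HH^{d-k}_X(\alpha)$.

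We check that Proposition \ref{key} applies to every $r=d-k$ that contributes to (\ref{leray}). Only the terms with $0\le i-k\le n-d$ occur. So $r\ge d-2$ if $i\le2$, and $r\le2$ if $i\ge n-2$. This covers case (i).

In case (ii), take a general point $x\in G\cap X^\circ$. Let $F$ be the fiber of $f$ through $x$, and let $F_0$ be an irreducible component through $x$ of the fiber of $F\to{\rm Alb}(F)$. Then $\dim F_0\ge d-q(F)$, and $F_0\subseteq G$ by the universal property of ${\rm Alb}(F)$. The bundle $\omega_G=\omega_X|_G$ is torsion on $F_0$, so all pluricanonical and plurianticanonical maps of $G$ contract $F_0$. The hypothesis now gives $d-q(F)\le\dim F_0\le5$.

In both cases we have proved the following.

\noindent
$(*)$~~\emph{If $\alpha\in V^i(\omega_X)$ is torsion, then $\rho(\id,\alpha)=(\id,\beta)$ for some $\beta$, and $h^i(X,\omega_X\otimes\alpha)=h^i(Y,\omega_Y\otimes\beta)$.}

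Each $V^i_m(\omega_X)$ is a finite union of torsion translates of abelian subvarieties, by Green--Lazarsfeld and Simpson \cite{GL}, \cite{simpson} (see also \cite{wang}). Its torsion points are therefore dense, and $(*)$ gives
$$\rho\big(\{\id\}\times V^i_m(\omega_X)\big)\subseteq\{\id\}\times V^i_m(\omega_Y).$$
The same argument applies to $\Phi^t$, since $q(F)=q(F')$. As condition (\ref{rouq}) with $\psi=\id$ is symmetric in $X$ and $Y$, this gives the opposite inclusion, and proves Theorem \ref{main}. \qed

\section{Further cases and applications}

\noindent
{\bf Kernels that are sheaves.}
For Theorem \ref{sheaf} we replace the signature argument by a non-vanishing statement valid in all degrees.

\begin{lemma}\label{ext}
Let $F$ be a smooth projective variety with torsion canonical bundle, and let $P$ be a torsion line bundle with $H^0(F,\Omega_F^r\otimes P)\ne0$. Then $\Ext^r(A,A\otimes P^{-1})\ne0$ for every nonzero coherent sheaf $A$ on $F$.
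\end{lemma}

\begin{proof}
Let $d=\dim F$. By the perfect pairing in (\ref{dual}), there are polyvector fields
$$\xi\in H^0(F,\wedge^rT_F\otimes P^{-1}),\qquad\xi'\in H^0(F,\wedge^{d-r}T_F\otimes P\otimes\omega_F)$$
whose wedge product is a nonzero element of $H^0(F,\wedge^dT_F\otimes\omega_F)=\C$. The Hochschild--Kostant--Rosenberg isomorphism turns them into morphisms
$$\OO_\Delta\longrightarrow\Delta_*P^{-1}[r]\longrightarrow\Delta_*\omega_F[d].$$
Let $\eta$ be the composition. For each $A$ it induces a morphism $\eta_A:A\to A\otimes\omega_F[d]$, which factors through $A\otimes P^{-1}[r]$. The Serre trace $\tau(A)$ of $\eta_A$ is the pairing of $\eta$ with the Hochschild Chern character of $A$. It is therefore a linear function of $\ch(A)$, by \cite[Theorem 4.5]{caldararu}.

For a point $x$, the morphism $\eta_{\OO_x}$ is a nonzero multiple of $(\xi\wedge\xi')(x)$ in $\Ext^d(\OO_x,\OO_x\otimes\omega_F)$. So $\tau(\OO_x)\ne0$. If $A$ has support of dimension $s$ and $L$ is ample, then $\ch(A)(\ch(L)-1)^s$ is a positive multiple of $\ch(\OO_x)$. Hence $\tau(A\otimes L^k)\neq0$ for some $k$. It follows that the group
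$$\Ext^r(A\otimes L^k,A\otimes L^k\otimes P^{-1})=\Ext^r(A,A\otimes P^{-1})$$
is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheaf}]
The hypothesis is symmetric in $\Phi$ and $\Phi^t$, so it is enough to prove $(*)$ for all $i$. Let $\alpha\in V^i(\omega_X)$ be torsion, with $\rho(\id,\alpha)=(\psi,\beta)$. By (\ref{leray}), some $\HH^r_X(\alpha)$ is nonzero.

For general $y\in Y^\circ$, the object $\Phi^t(\OO_y)$ is a shift of a sheaf $A$ supported on a fiber $F$ of $f$. Since ${\rm End}(A)=\C$, the functions on $B$ act on $A$ by scalars, so $A$ is an $\OO_F$-module. Lemma \ref{ext} gives $\Ext^*_F(A,A\otimes\alpha^{-1})\ne0$. The normal bundle $N$ of $F$ is trivial, so the lowest nonzero group survives in the spectral sequence
$$\Ext_F^j(A,A\otimes\alpha^{-1}\otimes\wedge^kN)\Longrightarrow\Ext^{j+k}_X(A,A\otimes\alpha^{-1}).$$
By (\ref{rouq}) we have $\Phi^t(\OO_y)\otimes\alpha^{-1}\simeq\Phi^t(\OO_{\psi(y)})$. We conclude that $\Ext^*_Y(\OO_y,\OO_{\psi(y)})\neq0$ for general $y$, and so $\psi=\id$.

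For $L$ sufficiently ample on $X$, the complex $E=\Phi(L)$ has rank $\pm\chi(A\otimes L)\neq0$. The trace then makes $\beta^{-1}$ a direct summand of $E^\vee\otimes E\otimes\beta^{-1}$. Since $E\otimes\beta^{-1}\simeq\Phi(L\otimes\alpha^{-1})$, we obtain
$$h^j(Y,\beta^{-1})\le\dim\Ext^j(E,E\otimes\beta^{-1})=h^j(X,\alpha^{-1})\quad{\rm for~all~}j.$$
The same argument for $\Phi^t$ gives the opposite inequality, and Serre duality gives $(*)$.
\end{proof}

\noindent
{\bf Fibrations over elliptic curves.}
Components that miss the origin detect some fibrations over abelian varieties. For a fibration $h:X\to C$ onto a curve, let $\Pic^0(X,h)$ be the subgroup of $\Pic^0(X)$ of line bundles that are trivial on the general fiber. By Beauville \cite[Corollaire 2.3]{beauville}, $V^{n-1}(\omega_X)$ has a one-dimensional component exactly when $X$ has a fibration $h$ onto an elliptic curve for which $\Pic^0(X,h)$ is disconnected. Theorem \ref{main}(i) therefore has the following consequence.

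\begin{corollary}
In every dimension, the existence of a fibration $h$ onto an elliptic curve with $\Pic^0(X,h)$ disconnected is a derived invariant.
\end{corollary}

\noindent
{\bf What remains.}
The proof shows that a counterexample to Conjecture \ref{conj} must have $3\le i\le n-3$ and $d-q(F)\ge6$. In dimension six this leaves only regular varieties with torsion canonical bundle, and $i=3$. There the strong form of the conjecture is the invariance of $h^{0,3}$, which I have not been able to prove. The present method stops at this point because the form $\int a^*a'$ is split on the diagonal $p-q=d-3$, so its signature cannot separate $H^{d-3,0}$ from $H^{d-2,1}$.

\end{document}
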